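\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,vlined,ruled]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{challenge}{Challenge}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\z}{{\boldsymbol z}}
\newcommand{\bt}{{\boldsymbol t}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\SPS}{\Sigma^{[k]}\Pi\Sigma}
\newcommand{\SPSP}{\Sigma^{[k]}\Pi\Sigma\Pi^{[\delta]}}

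\title{Derandomizing Irreducibility Testing and Factoring\\ for Circuits of Bounded Top Fan-in}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ and $\delta$ be constants. A $\SPSP$ circuit is a sum of $k$ products of polynomials of degree at most~$\delta$.
We derandomize Hilbert's Irreducibility Theorem for these circuits over~$\Q$.
This gives deterministic polynomial-time blackbox algorithms that
\begin{enumerate}
\item decide whether a $\SPSP$ circuit is irreducible, and count its distinct irreducible factors,
\item decide whether constantly many such circuits have a common complex zero, and compute the dimension of the zero set,
\item compute all irreducible factors of a depth-3 circuit of top fan-in~$k$ whose nonlinear factors have bounded multiplicity, for example of a squarefree one.
\end{enumerate}
The degrees of the factors are not restricted.
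To our knowledge, the best previous algorithms for irreducibility and factoring took subexponential time, even for depth~3.

We start from the projection that Dutta, Sinhababu, and Thierauf use for polynomials of constant degree.
With constantly many more variables, it preserves the joint distribution of the product gates modulo every large prime.
The number of factors can be read off this distribution.
\end{abstract}

\section{Introduction}

Algebraic circuits can be factored in randomized polynomial time~\cite{Kal89,KT90}.
Kopparty, Saraf, and Shpilka~\cite{KSS15} showed that removing the randomness is equivalent to derandomizing \emph{polynomial identity testing} (PIT) for general circuits.
Their reduction does not stay inside a restricted class.
So even for a class with a deterministic identity test, factoring remains a problem of its own; see the survey of Forbes and Shpilka~\cite{FS15}.

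A basic example is the class $\SPS$ of depth-3 circuits with constant top fan-in~$k$, the sums of $k$ products of linear polynomials.
It has had a polynomial-time identity test for almost twenty years~\cite{KS07}.
Its depth-4 generalization $\SPSP$ allows polynomials of constant degree~$\delta$ in the products.
We consider two problems.

\begin{challenge}[Irreducibility]\label{ch:irred}
Decide in deterministic polynomial time whether a given $\SPSP$ circuit computes an irreducible polynomial.
\end{challenge}

\begin{challenge}[Factoring]\label{ch:factor}
Compute the irreducible factors of a given $\SPS$ circuit in deterministic polynomial time.
\end{challenge}

We are not aware of an earlier solution to either problem, even for a sum of two products of linear polynomials.
We solve Challenge~\ref{ch:irred}.
We solve Challenge~\ref{ch:factor} when the nonlinear factors have bounded multiplicity, and leave its general case open.

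\paragraph{Irreducibility projection.}
The effective form of Hilbert's Irreducibility Theorem~\cite{Kal95} says that an irreducible polynomial of degree~$d$ stays irreducible on every plane whose parameters avoid the zeros of a \emph{certifying polynomial} of degree~$d^{O(1)}$.
Dutta, Sinhababu, and Thierauf~\cite{DST24} observed that for constant~$d$ this certificate never has to be found.
It has only polynomially many monomials, and one substitution $z_i \mapsto y^{w_i}t + y^{w_i'}$ keeps all such certificates nonzero.
They factor the projected polynomial and return to the original variables by inversion or interpolation.

In our setting $d$ is unbounded, so Kaltofen's certificate is too large.
We show that it can be replaced by polynomially many certificates of constant degree, each depending on constantly many of the polynomials at the bottom of the circuit.

\paragraph{PIT.}
Polynomial-time identity tests for $\SPS$ circuits are due to Kayal and Saxena~\cite{KS07} in the whitebox setting and to Saxena and Seshadhri~\cite{SS12} in the blackbox setting.
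Agrawal et al.~\cite{ASSS16} extended them to arbitrary polynomials in constantly many products.
For $\SPSP$ circuits, Dutta, Dwivedi, and Saxena~\cite{DDS21} gave a quasi-polynomial-time test.
Polynomial time was reached for $k=3$ by Garg, Oliveira, and Sengupta~\cite{GOS25}, see also~\cite{GW25}, and for $\delta=2$ by Garg et al.~\cite{GOSSS26}.
We do not use these tests. The zero polynomial is a degenerate case of our argument.

\paragraph{Factoring restricted circuits.}
For multilinear polynomials, factoring reduces to PIT for essentially the same class~\cite{SV10}.
The algorithms of~\cite{KRS24,DST24} find factors of constant degree, and those of~\cite{DST24} also sparse factors relative to suitable oracles.
The factors of a $\SPS$ circuit need not be of either kind.
Bhattacharjee et al.~\cite{BKRRSS25} factor all constant-depth circuits in subexponential time, which is the best bound we know for our two problems.
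Their recent reduction to whitebox PIT~\cite{BKRRSS26} needs identity tests for general constant-depth circuits, and so does not give polynomial time here.

\subsection{Our results}

\paragraph{Irreducibility.}
In Theorem~\ref{thm:HIT} we give an explicit projection to $k+3$ variables that preserves irreducibility and the number of distinct irreducible factors, over~$\Q$ and over~$\overline{\Q}$.
It works for every polynomial $P(T_1,\dots,T_k)$, where $P$ is arbitrary and the $T_i$ are products of polynomials of degree at most~$\delta$.
This solves Challenge~\ref{ch:irred} in the blackbox setting (Corollary~\ref{cor:test}).
With $3k+1$ variables, the projection also preserves the solvability and the codimension of systems of such equations (Corollary~\ref{cor:systems}).

\paragraph{Factors of depth-3 circuits.}
In Theorem~\ref{thm:factor} we compute blackboxes for all irreducible factors of a $\SPS$ circuit, together with their multiplicities.
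Linear factors may have any multiplicity.
Nonlinear factors may have any degree, but their multiplicities must be bounded by a constant.

\paragraph{Technique.}
Bogdanov~\cite{Bog05} built pseudorandom generators from projections that preserve irreducibility.
We argue in the opposite direction.
Theorem~\ref{thm:equi} shows that our projection preserves the distribution of $(T_1,\dots,T_k)$ modulo large primes, and the Lang--Weil estimate then counts the factors.
The primes appear only in the analysis.

A multiplicative character turns a product into a product of characters of its factors, whatever their number.
As the projection varies, the resulting character sums form a family that degenerates only where a constant-degree certificate vanishes.
Most projections give the right sum, by pairwise independence.
Deligne's theory of weights extends this to \emph{every} projection where the family does not degenerate.

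Several ingredients are borrowed.
The certificates come from Collins's cylindrical decomposition~\cite{Col75}.
Reading weights off mean squares is a standard method, see~\cite{Kat05}, and studying a map to a torus through its character twists is the viewpoint of Gabber and Loeser~\cite{GL96}.
For linear factors we divide and differentiate as in~\cite{DDS21}.
The factors are lifted as in~\cite{KT90} and~\cite[Section~4]{DST24}.

\section{Preliminaries}

Let $\z=(z_1,\dots,z_n)$. Polynomials have rational coefficients unless we say otherwise.
Factors are counted up to scalars, and \emph{absolute factors} are irreducible factors over~$\overline{\Q}$.

The class $\calC_{k,\delta}(n,d)$ consists of the polynomials
\[
f=P(T_1,\dots,T_k)
\]
of degree at most~$d$, where $P$ is any polynomial and each $T_i$ is a nonzero product, of degree at most~$d$, of polynomials of degree at most~$\delta$.
We write $g_1,\dots,g_m$ for the nonconstant polynomials in these products, so that $m\le kd$.
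The subclass $\calS_k(n,d)$ consists of the sums $f=T_1+\dots+T_k$ with $\delta=1$.
Running times are polynomial in $n$, $d$, and the bit length of the values returned by the blackbox.

\subsection{Projections and isolation}

Let $M$ be an $n\times(r+1)$ matrix with columns $M_0,\dots,M_r$, and let $\bt=(t_1,\dots,t_r)$. We write
\[
M[\bt]=M_0+t_1M_1+\dots+t_rM_r, \qquad f_M(\bt)=f(M[\bt]).
\]
A \emph{certificate} is a nonzero polynomial in the entries of~$M$.
A matrix is \emph{good} for a set~$\Gamma$ of certificates if none of them vanishes at it.

\begin{lemma}[Isolation {\cite[Section 2.6]{DST24}}, see also \cite{KS01}]\label{lem:isolation}
Let $r$ and $D$ be constants.
In time $n^{O(1)}$ one can compute integers $0\le w_{ij}\le n^{O(1)}$ such that the substitution $M(y)=(y^{w_{ij}})$ is injective on the monomials of degree at most~$D$ in the entries of~$M$.
Hence, if $\Gamma$ is a set of certificates of degree at most~$D$ over~$\overline{\Q}$, then $M(y)$ is good for~$\Gamma$ for all but $|\Gamma|\,n^{O(1)}$ integers~$y$.
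\end{lemma}

For $r=1$, the map $f\mapsto f_{M(y)}$ is the substitution of~\cite{DST24}.
For constant~$r$, we can interpolate $f_{M(y)}$ from the blackbox and factor it in deterministic polynomial time~\cite{Kal85}.

\subsection{Counting points}

Let $W\subseteq\A^n$ be a locally closed set defined over~$\Q$, of codimension at least~$b$.
Let $N(p)$ be the number of its components over~$\overline{\Q}$ of codimension~$b$ that are fixed by a Frobenius element at the prime~$p$.
The Lang--Weil estimate~\cite[Chapter~7]{Ser12} says that the \emph{density} of~$W$ is
\begin{equation}\label{eq:LW}
|W(\F_p)|/p^n=N(p)\,p^{-b}+O(p^{-b-1/2}) \qquad (p\to\infty).
\end{equation}

\begin{lemma}\label{lem:count}
Let $W\subseteq\A^n$ and $W'\subseteq\A^r$ be locally closed, defined over~$\Q$, and of codimension at least~$b$, possibly empty.
Suppose that their densities differ by $o(p^{-b})$.
Then they have the same number of components of codimension~$b$, both over~$\overline{\Q}$ and over~$\Q$.
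\end{lemma}

\begin{proof}
By~\eqref{eq:LW}, the two integers $N(p)$ agree for large~$p$.
By Chebotarev's theorem, the Galois group acts on the two sets of components with the same permutation character.
Its value at the identity is the number of components over~$\overline{\Q}$, and its average is the number over~$\Q$.
\end{proof}

We also use Weil's bound.
If $f$ is nonconstant and squarefree and $\chi$ is a nontrivial multiplicative character of~$\F_p$, then $\E_{\z\in\F_p^n}\chi(f(\z))=O(p^{-1/2})$.

\subsection{Sheaves and character sums}

Sheaves are constructible $\overline{\Q}_\ell$-sheaves with $\ell\ne p$, and we identify $\overline{\Q}_\ell$ with~$\C$.
A complex is \emph{lisse} if all its cohomology sheaves are.
Lisse sheaves are closed under kernels, cokernels, and extensions.
We write $\calL_\chi$ and $\calL_\psi$ for the Kummer and Artin--Schreier sheaves of a multiplicative character~$\chi$ and of a fixed nontrivial additive character~$\psi$.
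Besides the trace formula and proper base change, we need the following known facts.

\begin{theorem}\label{thm:facts}\mbox{}
\begin{enumerate}
\item[(a)] {\rm\cite[4.7.1]{Kat80}}
Let $B$ be a normal connected noetherian scheme on which $\ell$ is invertible, with generic point of characteristic zero.
Let $Z\subset\A^1_B$ be closed and finite \'etale over~$B$, and let $\pi:\A^1_B\setminus Z\to B$.
If $\calF$ is lisse, then $R\pi_!\calF$ is lisse.

\item[(b)] {\rm\cite[Finitude, 2.16 and Appendix]{Del77}}
Let $X,B$ be varieties over a field.
A sheaf on $X\times B$ that is pulled back from~$X$ is locally acyclic over~$B$.
Local acyclicity is a local property, and it is preserved by smooth pullback and by tensoring with a lisse sheaf.
The direct image of a locally acyclic sheaf under a proper map to~$B$ is lisse.

\item[(c)] {\rm\cite[3.3 and 3.4]{Del80}}
Over~$\F_p$, the functors $R^i\pi_!$ preserve mixed sheaves, and the irreducible constituents of a mixed lisse sheaf on a smooth variety are pure.
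Let $B$ be smooth and geometrically connected of dimension~$s$, and let $\calF$ be lisse and pure of weight~$w$ on~$B$, with trace function $t_{\calF}$.
Then, as $\nu\to\infty$,
\[
p^{-\nu s}\sum_{x\in B(\F_{p^\nu})}t_{\calF}(x)=\mathrm{Tr}(\mathrm{Frob}^\nu\mid\calF_{\rm geo})+O(p^{\nu(w-1)/2}).
\]
Here $\calF_{\rm geo}$ is the space of coinvariants of the geometric fundamental group. Its eigenvalues have absolute value~$p^{w/2}$.

\item[(d)] {\rm\cite[Theorem 12]{Kat01}}
Let $V$ be an affine variety over a finite field, and let $F,G_1,\dots,G_m$ be polynomials.
The total dimension of the compactly supported cohomology of $\calL_\psi(F)\otimes\bigotimes_j\calL_{\chi_j}(G_j)$ on $V[1/\prod_jG_j]$ is bounded in terms of the number of variables and the number and degrees of the polynomials involved.
The bound does not depend on the field or the characters.
\end{enumerate}
\end{theorem}

\section{Projections that preserve distributions}

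A \emph{reciprocal sum} of $g_1,\dots,g_m$ is a function $\sum_j\rho_j(1/g_j)$, where the $\rho_j$ are univariate polynomials.
We write $T=(T_1,\dots,T_k)$. The goal of this section is the following theorem.

\begin{theorem}[Equidistribution]\label{thm:equi}
Let $\delta$ and $r$ be constants, and let $g_1,\dots,g_m$ be nonconstant polynomials of degree at most~$\delta$.
There is a set~$\Gamma$ of $O(m^{O(1)})$ certificates of constant degree with the following property.
Let $M$ be a rational matrix that is good for~$\Gamma$, and let each of $T_1,\dots,T_k$ be a nonzero constant times a product of powers of the~$g_j$.
\begin{enumerate}
\item[(i)] For every $Z\subseteq\F_p^k$,
\[
\Pr_{\z\in\F_p^n}[T(\z)\in Z]-\Pr_{\bt\in\F_p^r}[T(M[\bt])\in Z]=O(p^{(k-r)/2}).
\]
\item[(ii)] Let $\delta=1$, and let $R_1,\dots,R_c$ be reciprocal sums of the~$g_j$.
For $Z\subseteq\F_p^{k+c}$, consider the event that no $g_j$ vanishes and $(T,R_1,\dots,R_c)\in Z$.
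Its probabilities at~$\z$ and at~$M[\bt]$ differ by $O(p^{(k+c-r)/2})$.
\end{enumerate}
The bounds on~$\Gamma$ depend only on $\delta$ and~$r$.
The constants in (i) and (ii) may depend on everything except $p$ and~$Z$.
\end{theorem}

Let $S$ be the affine space of all matrices~$M$, and let $S^\circ\subseteq S$ be the open set of good ones.
For $J\subseteq[m]$, let $U_J\subseteq\A^n$ be the set where no $g_j$ with $j\in J$ vanishes.
On $U_J$ over~$\F_p$ we consider the functions
\begin{equation}\label{eq:theta}
\theta(\z)=\psi(R(\z))\prod_{j\in J}\chi_j(g_j(\z)),
\end{equation}
and we extend them by zero.
Here the $\chi_j$ are any multiplicative characters.
If $\delta=1$, then $R$ is a reciprocal sum of the $g_j$ with $j\in J$, whose $\rho_j$ have degrees bounded independently of~$p$. If $\delta>1$, then $R=0$.

The function $\theta$ is the trace function of a lisse sheaf~$\calL$ on~$U_J$ of rank one and weight zero.
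We also write $\calL$ for its pullback to
\[
\calU_J=\{\,(M,\bt)\in S^\circ\times\A^r \mid M[\bt]\in U_J\,\},
\]
and we let $\pi:\calU_J\to S^\circ$ be the projection.
We first choose $\Gamma$ so that $R\pi_!\calL$ is lisse.

\subsection{Certificates for constant-degree polynomials}

\begin{lemma}\label{lem:tame}
There is a set~$\Gamma$ of $O(m^{2^r})$ certificates of degree at most $(16\delta)^{2^r}$ such that the following holds for all large~$p$.
For all $J$, all characters~$\chi_j$, and $R=0$, the complex $R\pi_!\calL$ is lisse on~$S^\circ$.
\end{lemma}

\begin{proof}
We define sets $\calA_i\subset\Q[M,t_1,\dots,t_i]$, starting with $\calA_r=\{g_j(M[\bt]) \mid j\in[m]\}$.
View the members of $\calA_i$ as polynomials in~$t_i$.
A \emph{truncation} of such a polynomial is obtained by deleting zero or more of its highest terms.
Let $\calA_{i-1}$ consist of
\begin{itemize}
\item all coefficients of the members of~$\calA_i$, and
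\item all minors of the Sylvester matrix of $AB$ and $\partial(AB)/\partial t_i$, for any two truncations $A,B$ of members of~$\calA_i$, possibly equal.
\end{itemize}
If the degrees in $\calA_i$ are at most~$D$, then those in $\calA_{i-1}$ are at most~$8D^2$, and $|\calA_{i-1}|=O_D(|\calA_i|^2)$.
The degrees in $\calA_r$ are at most~$2\delta$.
So the set~$\Gamma$ of nonzero members of~$\calA_0$ satisfies the claimed bounds.

Over~$\Q$, we now partition $S^\circ\times\A^i$ into smooth connected \emph{cells}, such that on each cell every member of~$\calA_i$ vanishes either everywhere or nowhere.
For $i=0$ the only cell is~$S^\circ$.

Let $C$ be a cell of level $i-1$.
Over~$C$, every member of~$\calA_i$ is either zero or equal to a truncation with invertible leading coefficient.
Let $A,B$ be two members of the second kind.
The Sylvester matrix has constant rank on~$C$, so the number of distinct roots of~$AB$ is the same at all geometric points of~$C$.

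Let $Q$ be the monic squarefree part of~$AB$ over the function field of~$C$.
Since $C$ is normal, the coefficients of~$Q$ are regular on~$C$.
At every point, $Q$ and $AB$ have the same set of roots, and there are $\deg Q$ of them.
Thus $Q$ is separable at every point, and the reduced zero set $Z_{AB}\subset C\times\A^1$ is finite \'etale over~$C$.

Taking $B=A$ shows that $Z_A$ is finite \'etale too.
Both $Z_A$ and $Z_B$ are unions of connected components of~$Z_{AB}$, so any two of their components are equal or disjoint.
Hence $Z=\bigcup_AZ_A$ is finite \'etale over~$C$.
The cells above~$C$ are the components of~$Z$ and the complement of~$Z$. They have the required property.

The final partition arises by repeatedly splitting off closed subsets.
Every cell of level~$r$ maps to~$S^\circ$ through a tower of $r$ maps.
Each map is finite \'etale or is the complement of a finite \'etale subscheme in the affine line.
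Moreover, every $\calU_J$ is a union of cells.
All of this remains true over $\Z[1/N]$ for some~$N$.

Let $p\nmid N$.
The ring~$\Z_p$ contains the $(p-1)$-th roots of unity, and $p-1$ is invertible in it.
So the Kummer sheaves, and with them~$\calL$, lift to~$\Z_p$.
The cells are smooth over~$\Z_p$, so their components are normal with generic points of characteristic zero.
By Theorem~\ref{thm:facts}(a), each step of a tower takes lisse complexes to lisse complexes.
By excision, $R\pi_!\calL$ is lisse on~$S^\circ$ over~$\Z_p$, and by base change it is lisse over~$\F_p$.
\end{proof}

\subsection{Certificates for linear polynomials}\label{sec:minors}

Let $\Lambda$ be a finite set of linear forms in $z_0,\dots,z_n$ over~$\overline{\Q}$.
The matrix~$M$ defines the linear map
\[
\widehat M:(t_0,\dots,t_r)\mapsto(t_0,\ t_0M_0+\dots+t_rM_r).
\]
Any linearly independent set of at most $r+1$ forms stays independent under~$\widehat M$ for some~$M$.
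Indeed, $z_0$ is sent to~$t_0$, and forms that are independent modulo~$z_0$ can be sent to arbitrary forms.
For each such subset of~$\Lambda$, choose a maximal minor of the pulled-back forms that is nonzero as a polynomial in~$M$.
This gives a set $\Gamma(\Lambda)$ of $O(|\Lambda|^{r+1})$ certificates of degree at most $r+1$.

\begin{lemma}\label{lem:wild}
Let $\delta=1$. Let $\Lambda$ consist of $\lambda_0=z_0$ and the homogenizations $\lambda_j$ of the~$g_j$, and let $\Gamma=\Gamma(\Lambda)$.
For all large~$p$ and all $J$, $\chi_j$, and~$R$, the complex $R\pi_!\calL$ is lisse on~$S^\circ$.
\end{lemma}

\begin{proof}
Extend $\calL$ by zero to $S^\circ\times\PP^r$.
By Theorem~\ref{thm:facts}(b), it suffices to show that this sheaf is locally acyclic over~$S^\circ$.

Fix a point $(M,\bt)$.
Let $I$ be the set of $j\in J\cup\{0\}$ such that $\lambda_j\circ\widehat M$ vanishes at~$\bt$.
The forms $\lambda_j$ with $j\in I$ have some rank $s\le r$, because $r+1$ independent ones would stay independent and have no common zero.
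Choose a coordinate $t_a$ that is nonzero at the point, with $a=0$ if $0\notin I$.
Put $y_j=(\lambda_j\circ\widehat M)/t_a$, so that $g_j=y_j/y_0$.

Choose a basis among the $\lambda_j$ with $j\in I$.
The corresponding $y_j$ define a map~$\eta$ to~$\A^s$.
Their numerators are independent and vanish at the point, so they are also independent of~$t_a$.
Hence $(M,\eta)$ is a smooth map to $S^\circ\times\A^s$ near the point.
For large~$p$, all $y_j$ with $j\in I$ are fixed linear combinations of the coordinates of~$\eta$.
The function $y_0$ is either one of these or equal to~$1$.

Near the point, $\calU_J$ is the set where no $y_j$ with $j\in I$ vanishes. Write $\calL=\calL'\otimes\calL''$ with
\[
\calL''=\bigotimes_{j\in J\setminus I}\calL_{\chi_j}(y_j)\otimes\calL_\psi\bigl(\rho_j(y_0/y_j)\bigr).
\]
The sheaf $\calL''$ is lisse in a neighborhood of the point.
The sheaf $\calL'$ involves only $y_0$ and the $y_j$ with $j\in I$, so its extension by zero is pulled back by~$\eta$.
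Theorem~\ref{thm:facts}(b) now gives local acyclicity.
\end{proof}

\subsection{From most projections to all good projections}

Let $\Gamma$ be the set from Lemma~\ref{lem:tame} if $\delta>1$, and the set from Lemma~\ref{lem:wild} if $\delta=1$.

\begin{lemma}\label{lem:pointwise}
There is a constant~$K$ such that for all large~$p$, all functions~$\theta$ as in~\eqref{eq:theta}, and all $M\in S^\circ(\F_p)$,
\[
\Bigl|\E_{\bt\in\F_p^r}\theta(M[\bt])-\E_{\z\in\F_p^n}\theta(\z)\Bigr|\le Kp^{-r/2}.
\]
\end{lemma}

\begin{proof}
Let $\theta_\nu$ be the trace function of~$\calL$ over~$\F_{p^\nu}$, extended by zero.
For $M\in S(\F_{p^\nu})$ put
\[
e_\nu(M)=\E_{\bt}\theta_\nu(M[\bt])-\E_{\z}\theta_\nu(\z).
\]
For a uniformly random~$M$, the $p^{\nu r}$ points $M[\bt]$ are uniform and pairwise independent.
Since $|\theta_\nu|\le1$, we get
\begin{equation}\label{eq:variance}
\E_{M\in S(\F_{p^\nu})}|e_\nu(M)|^2\le p^{-\nu r}.
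\end{equation}

On $S^\circ$, the function $e_\nu$ is the trace function of the virtual lisse sheaf
\[
\sum_i(-1)^i\,[R^i\pi_!\calL(r)]-\sum_i(-1)^i\,[H^i_c(U_{J,\overline{\F}_p},\calL)(n)].
\]
Cancel common constituents and write it as $\sum_ia_i[\calF_i]$, with $a_i\ne0$ and pairwise non-isomorphic irreducible lisse sheaves~$\calF_i$.
By Theorem~\ref{thm:facts}(c), each $\calF_i$ is pure of some weight~$w_i$.
After adjoining variables for the $1/g_j$, Theorem~\ref{thm:facts}(d) shows that $\sum_i|a_i|\,\mathrm{rank}\,\calF_i\le K$, with $K$ independent of $p$ and~$\theta$.
So it suffices to prove that all $w_i\le-r$.

Suppose that the largest weight is $w_1>-r$. Let $s=\dim S$ and
\[
b_\nu=p^{-\nu s}\sum_{M\in S^\circ(\F_{p^\nu})}e_\nu(M)\,t_{\calF_1^\vee}(M).
\]
By~\eqref{eq:variance} and the Cauchy--Schwarz inequality, $b_\nu=O(p^{-\nu(r+w_1)/2})$, which tends to zero.
On the other hand, Theorem~\ref{thm:facts}(c) gives
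\[
b_\nu=\sum_{i:\,w_i=w_1}a_i\,\mathrm{Tr}\bigl(\mathrm{Frob}^\nu\mid(\calF_i\otimes\calF_1^\vee)_{\rm geo}\bigr)+o(1).
\]
All eigenvalues here have absolute value~$1$.
The eigenvalue~$1$ occurs on $(\calF_i\otimes\calF_1^\vee)_{\rm geo}$ exactly if there is a nonzero morphism $\calF_i\to\calF_1$, that is, exactly if $i=1$.
Therefore $(b_1+\dots+b_\nu)/\nu$ tends to a positive multiple of~$a_1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
For large~$p$, the matrix~$M$ reduces to a point of $S^\circ(\F_p)$.

For~(ii), let $G=(\F_p^\times)^k\times\F_p^c$.
For $\gamma\in G$, let $\Delta(\gamma)$ be the difference of the two probabilities that no $g_j$ vanishes and $(T,R_1,\dots,R_c)=\gamma$.
A character of~$G$, evaluated at $(T,R_1,\dots,R_c)$, is a root of unity times a function~\eqref{eq:theta} with $J=[m]$.
By Lemma~\ref{lem:pointwise} and Parseval's identity, $\sum_\gamma|\Delta(\gamma)|^2\le K^2p^{-r}$.
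Hence
\[
\sum_\gamma|\Delta(\gamma)|\le K\,|G|^{1/2}p^{-r/2}\le Kp^{(k+c-r)/2}.
\]

For~(i), let $I\subseteq[k]$, and let $J$ index the $g_j$ that occur in the $T_i$ with $i\in I$.
The same argument with $c=0$ gives the bound for every event of the form $(T_i)_{i\in I}\in Z'$ with $Z'\subseteq(\F_p^\times)^I$.
Now split $Z$ according to the set of nonzero coordinates.
By inclusion--exclusion, the indicator of $T\in Z$ is a signed sum of at most $4^k$ indicators of such events.
\end{proof}

\section{Testing irreducibility}

\begin{theorem}[Derandomized Hilbert Irreducibility]\label{thm:HIT}
Let $k,\delta$ be constants and $r=k+3$.
One can compute in polynomial time the exponents of a matrix $M(y)$ and a bound $B=(nd)^{O(1)}$ such that the following holds.
For every $f\in\calC_{k,\delta}(n,d)$ and all but $B$ integers~$y$, the matrix $M=M(y)$ satisfies:
\begin{enumerate}
\item[(i)] $f_M=0$ if and only if $f=0$.
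\item[(ii)] If $f\neq0$, then $f$ and $f_M$ have the same number of distinct irreducible factors, over~$\Q$ and over~$\overline{\Q}$.
\item[(iii)] $f_M$ is irreducible if and only if $f$ is, over~$\Q$ and over~$\overline{\Q}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Gamma$ be the set from Theorem~\ref{thm:equi}.
By Lemma~\ref{lem:isolation}, $M(y)$ is good for all but $(nd)^{O(1)}$ values of~$y$. Fix a good~$M$.
Since $f$ is a function of~$T$, Theorem~\ref{thm:equi}(i) shows that the distributions of $f$ and $f_M$ modulo~$p$ have statistical distance $O(p^{-3/2})$.

In particular, the densities of the two zero sets differ by $O(p^{-3/2})$.
Lemma~\ref{lem:count} with $b=0$ gives~(i), and with $b=1$ it gives~(ii).

For~(iii), we may assume by~(ii) that both polynomials have exactly one distinct irreducible factor over~$\Q$.
If $f=ah^e$ with $a\in\Q$ and $e\ge2$, then $f_M=a\,h_M^e$ is reducible.
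Conversely, let $f$ be irreducible and suppose that $f_M=aq^e$ with $e\ge2$.
Take a large prime $p\equiv1\pmod e$ and a character~$\chi$ of order~$e$.
Then $|\E\chi(f_M)|=1-O(1/p)$, while $\E\chi(f)=O(p^{-1/2})$ by Weil's bound.
This contradicts the bound on the statistical distance.

Finally, a polynomial is irreducible over~$\overline{\Q}$ exactly if it is irreducible over~$\Q$ and has one absolute factor.
\end{proof}

\begin{corollary}[Irreducibility test]\label{cor:test}
Given a blackbox for $f\in\calC_{k,\delta}(n,d)$, one can decide whether $f$ is irreducible, and count its distinct irreducible factors, in deterministic polynomial time.
\end{corollary}

\begin{proof}
We use Algorithm~\ref{alg:irred}.
By Theorem~\ref{thm:HIT}, more than half of the recorded answers are correct.
The entries of each $M(y)$ have polynomially many bits, and each $f_{M(y)}$ has $k+3$ variables and degree at most~$d$.
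\end{proof}

\begin{algorithm}[htb]
\caption{{\sc Irreducibility-Test}}\label{alg:irred}
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{A blackbox for $f\in\calC_{k,\delta}(n,d)$.}
\Output{Whether $f$ is zero, whether it is irreducible, and its number of distinct factors.}
\BlankLine
Compute $M(y)$ and $B$ as in Theorem~\ref{thm:HIT}\;
\For{$y=1,\dots,2B+1$}{
Interpolate and factor $f_{M(y)}$\;
Record the answer to the three questions for $f_{M(y)}$\;
}
\Return{the most frequent answer}
\end{algorithm}

\subsection{Systems of equations}

\begin{corollary}[Common zeros]\label{cor:systems}
Let $f_1,\dots,f_s\in\calC_{k,\delta}(n,d)$ be polynomials in the same products $T_1,\dots,T_k$, given as blackboxes.
In deterministic polynomial time one can decide whether they have a common complex zero, and compute the dimension of their zero set.
\end{corollary}

\begin{proof}
Take $r=3k+1$ and a good matrix~$M$.
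Let $W$ and $W'$ be the common zero sets of the $f_i$ and of the $(f_i)_M$.
Each is a union of fibers of a map to~$\A^k$, so each is empty or has codimension at most~$k$.

Suppose that they are not both empty, and let $b\le k$ be the smaller codimension.
By Theorem~\ref{thm:equi}(i), the densities differ by $O(p^{-k-1/2})$.
By Lemma~\ref{lem:count}, both sets are nonempty of codimension~$b$.

For a constant number of variables, emptiness and dimension can be computed in polynomial time by quantifier elimination~\cite{CG84}.
We take the most frequent answer as in Algorithm~\ref{alg:irred}.
\end{proof}

This applies to any constant number of $\SPSP$ circuits, by pooling their product gates.

\section{Computing the factors of depth-3 circuits}

Knowing the number of factors is not enough for computing them.
The polynomial $x(xy+z)$ and its restriction $x^2y$ to $z=0$ have the same distribution over every finite field, but their factors do not correspond.
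For $\delta=1$ we exclude this behavior in two steps.
Linear factors are treated directly. For the other factors we add derivatives to the distribution.

\subsection{Linear factors}

Let $\Lambda$ be a finite set of nonzero linear forms on a complex vector space, where proportional forms are identified.
A subspace~$L$ is \emph{$\rho$-generic} if every linearly independent set of at most $\rho$ forms of~$\Lambda$ stays independent on~$L$.

A \emph{monomial} is a nonzero constant times a product of powers of forms in~$\Lambda$.
Let $V_c$ be the linear span of the reciprocals of the monomials that involve at most $c$ distinct forms.
Then $V_cV_{c'}\subseteq V_{c+c'}$, and $V_c$ is closed under directional derivatives.
For a monomial~$T$ we have $\partial_vT/T\in V_1$.

Let $L$ be $\rho$-generic with $\rho\geq2$, and let $\lambda\in\Lambda$ and $H=\ker\lambda$.
Choose $v\in L$ with $\lambda(v)=1$, write points as $w+uv$ with $w\in H$, and expand functions as Laurent series in~$u$.
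The order of the series is denoted by~$\ord_\lambda$.
The other forms of~$\Lambda$ restrict to nonzero forms on~$H$, and $L\cap H$ is $(\rho-1)$-generic for them.
The coefficients of an element of~$V_c$ lie in the corresponding space $V_c(H)$, and those of the negative powers of~$u$ lie in $V_{c-1}(H)$.
Expansion commutes with restriction to~$L$.

\begin{lemma}\label{lem:linear}
Let $E=\sum_{i=1}^kT_iG_i\ne0$, where the $T_i$ are monomials, $G_i\in V_c\setminus\{0\}$, and all $T_iG_i$ are homogeneous of the same degree.
Let $\rho=2^{k-1}(c+1)$.
\begin{enumerate}
\item[(i)] If $L$ is $\rho$-generic, then $E|_L\ne0$.
\item[(ii)] If $L$ is $(\rho+1)$-generic, then $\ord_\lambda(E|_L)=\ord_\lambda E$ for every $\lambda\in\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show by induction on~$c$ that a nonzero $G\in V_c$ stays nonzero on every $(c+1)$-generic subspace.
If $G$ has no pole, it is a polynomial whose homogeneous components have degree at most~$0$, so it is constant.
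Otherwise $G$ has a pole along some $\lambda\in\Lambda$.
Its leading coefficient lies in $V_{c-1}(H)$ and is nonzero on $L\cap H$ by induction.

This proves (i) for $k=1$.
Applied to leading coefficients, it also shows that under the hypothesis of~(ii) every $T_i$ and every $G_i$ keeps its order on~$L$.
In particular, (ii) holds for $k=1$.

Let $k>1$ and $\Phi=E/(T_kG_k)$. For any direction~$v$ we have
\begin{equation}\label{eq:derive}
\partial_v\Phi=\frac{\sum_{i<k}T_iG_i'}{T_kG_k^2},\qquad
G_i'=\Bigl(\frac{\partial_vT_i}{T_i}-\frac{\partial_vT_k}{T_k}\Bigr)G_iG_k+G_k\,\partial_vG_i-G_i\,\partial_vG_k\in V_{2c+1}.
\end{equation}
The numerator has the form required in the lemma, with at most $k-1$ terms, and $2^{k-2}(2c+2)=\rho$.

For~(i), suppose first that $\partial_v\Phi\ne0$ for some $v\in L$.
By induction, $\partial_v\Phi$ is nonzero on~$L$, so $\Phi|_L\neq0$.
Otherwise $\Phi$ is invariant under translation by~$L$.
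It is homogeneous of degree~$0$ and regular at a general point $a\in L$.
Hence $\Phi(\z)=\Phi(\varepsilon\z)=\Phi(a+\varepsilon\z)$, which tends to $\Phi(a)$ as $\varepsilon\to0$.
So $\Phi$ is a nonzero constant, and again $E|_L\ne0$.

For~(ii), renumber so that $T_kG_k$ has the smallest order along~$\lambda$.
Then $\ord_\lambda\Phi\ge0$. Let $\Phi_0$ be the coefficient of~$u^0$ in~$\Phi$.
Up to the leading coefficient of $T_kG_k$, it is the sum of the leading coefficients of the terms of smallest order.

If $\Phi_0\ne0$, then $\Phi_0$ is nonzero on $L\cap H$ by part~(i) applied on~$H$. So $\Phi$ has order~$0$ on~$L$ as well.
If $\Phi_0=0$, then $\ord_\lambda\Phi=1+\ord_\lambda\partial_v\Phi$, both on the whole space and on~$L$, where $v$ is the direction of the expansion.
The right-hand sides agree by~\eqref{eq:derive} and induction.
\end{proof}

\subsection{Nonlinear factors}

\begin{lemma}\label{lem:pattern}
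Let $k,\mu$ be constants and $r=\max\{2^{k-1},\,k(\mu+1)+3\}$.
Let $f\in\calS_k(n,d)$ be nonzero, and assume that its nonlinear absolute factors have multiplicity at most~$\mu$.
For all but $(nd)^{O(1)}$ integers~$y$, the matrix $M=M(y)$ maps the distinct irreducible factors of~$f$ to distinct irreducible polynomials of the same degrees.
This holds over~$\overline{\Q}$ and over~$\Q$.
\end{lemma}

\begin{proof}
Let $\Lambda$ consist of $z_0$ and the homogenizations of the~$g_j$ and of the linear absolute factors of~$f$.
Let $M$ be good for $\Gamma(\Lambda)$ and for the set in Theorem~\ref{thm:equi}.
By Lemma~\ref{lem:isolation}, this excludes only $(nd)^{O(1)}$ values of~$y$.
The image of~$\widehat M$ is $(r+1)$-generic for~$\Lambda$.

Homogenize $T_1,\dots,T_k$ to a common degree, and apply Lemma~\ref{lem:linear}(ii) with $c=0$ to their sum.
For $\lambda=z_0$ we get $\deg f_M=\deg f$, so every factor of~$f$ keeps its degree.
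Write $f=f'h$, where $f'$ is the product of the linear absolute factors with their multiplicities.
The other forms of~$\Lambda$ stay pairwise non-proportional and keep their multiplicities.
So none of their restrictions divides~$h_M$.

Since the degree is preserved, there is a rational direction~$v$ in the span of $M_1,\dots,M_r$ at which the top homogeneous component of~$f$ is nonzero.
Then $\partial_v$ is also a derivative in the variables~$\bt$, and no absolute factor of $f$ or of $f_M$ is annihilated by it.
For $1\le j\le\mu+1$ let
\[
W_j=\{\,\z \mid g_1(\z)\cdots g_m(\z)\ne0,\ \ f(\z)=\partial_vf(\z)=\dots=\partial_v^{j-1}f(\z)=0\,\},
\]
and let $W_j'\subseteq\A^r$ be its preimage under $\bt\mapsto M[\bt]$.
The components of~$W_j$ of codimension one correspond to the absolute factors of~$f$ of multiplicity at least~$j$, other than the~$g_i$.
The same holds for $W_j'$ and~$f_M$.

The functions $R_{i,a}=\partial_v^{a-1}(\partial_vT_i/T_i)$, for $i\in[k]$ and $a\in[\mu]$, are reciprocal sums.
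Each $\partial_v^af$ with $a\le\mu$ is a polynomial in them and the~$T_i$.
So Theorem~\ref{thm:equi}(ii) applies with $c=k\mu$, and the densities of $W_j$ and $W_j'$ differ by $O(p^{-3/2})$.
By Lemma~\ref{lem:count}, the two sets have the same number of components of codimension one.

The factors of~$f'$ contribute equally to both counts.
Hence, for every $j\le\mu+1$, the polynomials $h$ and $h_M$ have the same number of absolute factors of multiplicity at least~$j$.
For $j=\mu+1$ this number is zero.
Summing over~$j$, we see that $h$ and $h_M$ have the same number of absolute factors, counted with multiplicity.
Every factor of~$h$ stays nonconstant, so every one stays irreducible.
By the case $j=1$, they also stay distinct.

This proves the claim over~$\overline{\Q}$.
The bijection between the absolute factors commutes with the Galois action, so the claim over~$\Q$ follows.
\end{proof}

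\subsection{The factoring algorithm}

\begin{theorem}[Factors of depth-3 circuits]\label{thm:factor}
Let $k,\mu$ be constants.
Let a nonzero $f\in\calS_k(n,d)$ be given as a blackbox, and assume that its nonlinear absolute factors have multiplicity at most~$\mu$.
In deterministic polynomial time one can compute the factorization $f=a\,h_1^{e_1}\cdots h_s^{e_s}$ over~$\Q$, in the following sense.
The algorithm outputs $a$ and the multiplicities~$e_i$, and it evaluates the irreducible factors~$h_i$ at any given rational point.
\end{theorem}

\begin{proof}
The \emph{type} of a nonzero polynomial consists of its degree and its numbers of irreducible factors over~$\Q$, with and without multiplicity.
Let $B$ bound the number of exceptions in Lemma~\ref{lem:pattern}.
Among $y=1,\dots,2B+1$, the most frequent type of $f_{M(y)}$ is the type of~$f$.

Fix any $M=M(y)$ that attains this type.
All factors of~$f$ keep their degrees under~$M$.
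As the two counts are preserved, they stay irreducible and distinct.
So if $f_M=a\,q_1^{e_1}\cdots q_s^{e_s}$ is the factorization of~$f_M$, we can scale the factors of~$f$ such that $(h_i)_M=q_i$.

To evaluate them at a point~$\omega$, take a new variable~$u$ and consider
\[
F(\bt,u)=f\bigl(M[\bt]+u(\omega-M_0)\bigr),\qquad H_i(\bt,u)=h_i\bigl(M[\bt]+u(\omega-M_0)\bigr).
\]
We have $H_i(\bt,0)=q_i$ and $\deg H_i=\deg q_i$.
A proper factorization of~$H_i$ would therefore give one of~$q_i$, so $H_i$ is irreducible.
Thus $H_i$ is the unique irreducible factor of~$F$ that specializes to~$q_i$ at $u=0$, and $h_i(\omega)=H_i(\boldsymbol 0,1)$.

Algorithm~\ref{alg:factor} lists the steps.
It interpolates and factors polynomially many polynomials of degree at most~$d$ in at most $r+1$ variables.
\end{proof}

\begin{algorithm}[htb]
\caption{{\sc Depth-3-Factors}}\label{alg:factor}
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
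\Input{A blackbox for $f$ as in Theorem~\ref{thm:factor}, and a point $\omega\in\Q^n$.}
\Output{The constant $a$ and the pairs $(h_i(\omega),e_i)$.}
\BlankLine
Interpolate and factor $f_{M(y)}$ for $y=1,\dots,2B+1$\;
Let $M$ be the first of these matrices that attains the most frequent type\;
Write $f_M=a\,q_1^{e_1}\cdots q_s^{e_s}$ \tcc*{does not depend on $\omega$}
Interpolate and factor $F(\bt,u)=f(M[\bt]+u(\omega-M_0))$\;
\For{$i=1,\dots,s$}{
Find the irreducible factor $H_i$ of $F$, scaled such that $H_i(\bt,0)=q_i$\;
}
\Return{$a$ and $(H_i(\boldsymbol 0,1),e_i)$ for $i=1,\dots,s$}
\end{algorithm}

\section*{Conclusion}

The following questions remain open.

\begin{enumerate}
\item Can the bound on the multiplicities in Theorem~\ref{thm:factor} be removed?
Our proof adds $k$ coordinates to the distribution for each derivative, so the number of variables grows with~$\mu$.

\item Can $\SPSP$ circuits be factored completely in deterministic polynomial time?
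There is a concrete obstacle. Let $g_1,\dots,g_m$ have degree less than~$\delta$, and let $\zeta$ be a primitive $e$-th root of unity. Then
\[
\prod_{i=1}^m\prod_{j=1}^e(1-\zeta^jxg_i)-1=-x^e\sum_{i=1}^mg_i^e+O(x^{2e})
\]
is a $\Sigma^{[2]}\Pi\Sigma\Pi^{[\delta]}$ circuit over~$\Q(\zeta)$.
The factor~$x$ has multiplicity exactly~$e$ if and only if $\sum_ig_i^e\ne0$.
So computing multiplicities over cyclotomic fields contains PIT for sums of powers of constant-degree polynomials.
For that problem the best general bound we know is quasi-polynomial~\cite{For15}.
The squarefree case may be easier.

\item Does Theorem~\ref{thm:HIT} hold over fields of small characteristic?
Lemma~\ref{lem:tame} lifts the sheaves to characteristic zero, and multiplicative characters do not detect $p$-th powers.
\end{enumerate}

\end{document}
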